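\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sing}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\ul}{\underline}
\newcommand{\vol}{\mathrm{vol}}

\title{Nets of causal diamonds and $C^0$ strong cosmic censorship\\
in spherical collapse and in Gowdy spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a criterion which excludes continuous extensions of a spacetime through a singularity. It rests on counting small causal diamonds along the boundary of a hypothetical extension, and it assumes neither symmetry nor field equations for the extension. With it we prove the $C^0$ formulation of strong cosmic censorship in two classical large data settings.
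\begin{itemize}
\item Christodoulou's generic solutions of the spherically symmetric Einstein--scalar field equations have no future extension with a continuous metric. This was known for spherically symmetric extensions.
\item A $T^3$-Gowdy vacuum spacetime has no continuous extension, unless its asymptotic velocity equals one on a residual subset of some interval. Hence Ringstr\"om's open and dense set of data gives $C^0$-inextendible developments. This was known for $C^2$ extensions.
\end{itemize}
In both cases the criterion is checked through a monotonicity formula along timelike geodesics.
\end{abstract}

\tableofcontents

\section{Introduction}
Strong cosmic censorship predicts that the maximal globally hyperbolic development of generic initial data for Einstein's equations cannot be extended. The content of this prediction depends on the regularity asked of an extension. Unbounded curvature rules out $C^2$ metrics, but leaves room for weak solutions. The most demanding version, the \emph{$C^0$ formulation}, forbids every extension with a continuous metric. It fails in the interior of black holes which settle down to a rotating Kerr solution \cite{DL}, and it is expected to hold where the singularity is spacelike.
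\smallskip

Two infinite-dimensional families of solutions are the standard test cases. The first describes the spherical collapse of a massless scalar field. Christodoulou \cite{Chr91,Chr93,Chr99} showed that a generic solution either disperses or forms a black hole with a spacelike singularity, where the area radius vanishes. This excludes continuous extensions \emph{which are themselves spherically symmetric}. The second family consists of the $T^3$-Gowdy vacuum spacetimes. After the polarized case had been settled in \cite{CIM}, Ringstr\"om \cite{Rin06,Rin09} proved that generic Gowdy spacetimes are $C^2$-inextendible.
\smallskip

The study of arbitrary continuous extensions began with Sbierski's theorem that the Schwarzschild spacetime is $C^0$-inextendible \cite{Sbi18a,Sbi18b}. Timelike geodesic completeness was then shown to be an obstruction in \cite{GLS,MiS}. Among incomplete spacetimes, inextendibility has been proved for the Kasner metrics \cite{Mie}, for classes of FLRW models without particle horizons \cite{Sbi23,Lin}, for warped product black holes with static exterior \cite{Mos,Gun}, and most recently for a class of Vaidya metrics \cite{MSS}. All of these are explicit metrics, given up to functions of one variable. For more general anisotropic singularities, Chru\'sciel and Klinger \cite{CK} showed under suitable assumptions that the boundary of an extension must be non-compact and null almost everywhere. They left that case open. To the best of our knowledge, the $C^0$-inextendibility of Christodoulou's and of Ringstr\"om's generic solutions has remained an open problem.
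\smallskip

We take the blow-up viewpoint from the Lorentzian Gromov--Hausdorff theory of Mondino and S\"amann \cite{MS}. They describe a Lorentzian space by finite nets of small causal diamonds and by the time-separations of their vertices. Such data involve no derivatives of the metric, and they behave well under uniform approximation, cf.\ \cite[Thm.\ 10.1]{MS}. Our families of diamonds resemble these nets, though we use none of the theorems of \cite{MS}. If a continuous extension exists, then along its boundary the nets of diamonds must look Minkowskian at every small scale. The field equations will show that there is not enough volume near the singularity to hold such nets. The causal character of the boundary plays no role in this argument.

\subsection*{Main results and outline of the paper}
Section \ref{sec-ext} fixes the setting and recalls boundary charts. In Section \ref{sec-net} we prove the general criterion, Theorem \ref{thm-crit}. It applies to a region which carries a time function $t$, vanishing at the singularity, and a weight $F$ with three properties:
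\begin{itemize}
\item the logarithmic rates of $F$ and $t$ along causal curves are comparable;
\item $F|\dot t|/t$ is non-increasing along timelike geodesics;
\item the integral of $1/F$ over $\{t<\delta\}$ is bounded by a positive power of $\delta$.
\end{itemize}

Section \ref{sec-sph} treats spherical collapse. We call a solution \emph{censored} if it has the Penrose diagram found by Christodoulou for generic data (Definition \ref{def-cens}).

\medskip\noindent\textbf{Theorem \ref{thm-sph}} ($C^0$ censorship in spherical collapse)\textbf{.}
\emph{Every censored solution of the spherically symmetric Einstein--scalar field equations is future $C^0$-inextendible. In particular, this holds for Christodoulou's generic solutions. No symmetry is assumed for the extension.}
\medskip

In Section \ref{sec-gow} we turn to Gowdy spacetimes, whose singularity is described by the asymptotic velocity $v_\infty\colon S^1\to[0,\infty)$.

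\medskip\noindent\textbf{Theorem \ref{thm-gow}} ($C^0$ censorship in Gowdy spacetimes)\textbf{.}
\emph{If a $T^3$-Gowdy vacuum spacetime has a $C^0$-extension, then $\{v_\infty\ne1\}$ is meagre in some open interval. In particular, the development is $C^0$-inextendible for an open and dense set of smooth Gowdy data.}

\begin{rem}
Neither theorem holds for all data. The naked singularities of \cite{Chr94} extend continuously through a Cauchy horizon, and so does the flat Kasner solution, for which $v_\infty\equiv1$. The two genericity statements are quoted from \cite{Chr99,Rin09} and are not improved here. In particular, genericity in spherical collapse refers to Christodoulou's absolutely continuous class, which is why we allow solutions of low regularity.
\end{rem}

Several further ingredients have predecessors. Boundary charts and the use of causal homotopies are due to Sbierski \cite{Sbi18a,Sbi18b}. Maximizers of a continuous metric were used to produce geodesics of the original spacetime in \cite{GLS,MiS}. The expectation that a collapse of volume obstructs extensions goes back to Tipler \cite{Tip}, and Le \cite{Le} has used volumes of diamonds to exclude extensions with additional causal properties.

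\section{Continuous extensions}\label{sec-ext}
Throughout, $(M,g)$ is a connected, time-oriented Lorentzian manifold of dimension $n$ with continuous metric. Causal curves are locally Lipschitz, and $I^+$ is defined by piecewise $C^1$ timelike curves, so that it is open. In place of global hyperbolicity we use the following property, which is evident in both applications.
\begin{enumerate}
\item[(P)] There is a continuous function $T\colon M\to\R$, non-decreasing along future directed causal curves, such that every past directed causal curve on which $T$ is bounded below stays in a compact set.
\end{enumerate}

\begin{defi}[Extensions and future boundary points]
A \emph{$C^0$-extension} is an isometric embedding of $M$ as a proper open subset of a connected $n$-manifold $\tilde M$ with a continuous Lorentzian metric $\tilde g$. The embedding is of class $C^1$, and it is taken to be smooth when $g$ is smooth.

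A point $p\in\tilde M\setminus M$ is a \emph{future boundary point} if there is a smooth timelike curve $\gamma\colon[-1,0]\to\tilde M$ with $\gamma(0)=p$ such that $\gamma|_{[-1,0)}$ is a future directed curve in $M$. We call $M$ \emph{future $C^0$-inextendible} if no $C^0$-extension has a future boundary point.
\end{defi}

We write $x=(x^0,\ul x)\in\R\times\R^{n-1}$. The Minkowski metric is $g_0$, the Euclidean norm is $|\cdot|$, and $B_a\subset\R^{n-1}$ is the open ball of radius $a$ about $0$.

\begin{defi}[Boundary chart]\label{def-chart}
Let $0<\eps\le\frac1{10}$. An \emph{$\eps$-boundary chart} at $p$ is a chart of $\tilde M$ centred at $p$, with image $R=(-a_0,a_0)\times B_{a_1}$ and $a_1<a_0/4$, together with a $2$-Lipschitz function $h\colon B_{a_1}\to\R$ with $h(0)=0$, such that:
\begin{enumerate}[(i)]
\item $\tilde g=g_0$ at $0$, and $|\tilde g(X,X)-g_0(X,X)|\le\eps|X|^2$ on $R$;
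\item the set $R_<:=\{x\in R: x^0<h(\ul x)\}$ lies in $M$, the vector field $\partial_0$ is future directed on it, and the graph of $h$ is disjoint from $M$;
\item a causal curve in $R$ which starts in $R_<$, and along which $x^0$ decreases, stays in $R_<$.
\end{enumerate}
The curves $s\mapsto(s,y)$, $s<h(y)$, are the \emph{lines} of the chart. The point of \emph{depth} $d$ on such a line is $x_y(d):=(h(y)-d,y)$.
\end{defi}

Each line is future inextendible in $M$ and ends at a future boundary point. Shrinking $a_0$ and $a_1$ makes $\eps$ as small as we wish. By (i), non-zero vectors with $|\ul X|\le|X^0|/2$ are timelike, and causal vectors satisfy $|\ul X|\le2|X^0|$. Thus the causal diamond $J(x,z)$ of $(R,\tilde g)$ lies in the compact set
\[
D(x,z):=\{w\in\R^n:\ |\ul w-\ul x|\le2(w^0-x^0),\ |\ul z-\ul w|\le2(z^0-w^0)\}.
\]
By (iii), $J(x,z)\subset R_<$ whenever $z\in R_<$.

The next two lemmas are essentially \cite[Prop.\ 2.2]{Sbi18b} and \cite[Lem.\ 2.12]{Sbi22}. We include proofs at the regularity that we need.

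\begin{lem}[Existence of boundary charts]\label{lem-chart}
Assume {\rm(P)}. Let $\gamma$ end at a future boundary point $p$, and let $x\ne p$ be a point of $\gamma$. Then there is a boundary chart at $p$ with $R_<\subset I^+(x)$.
\end{lem}
\begin{proof}
Take coordinates centred at $p$ in which $\gamma$ is the $x^0$-axis near $p$ and $\tilde g(0)=g_0$. Choose $a_0$ so small that (i) holds on $[-a_0,a_0]\times \overline B_{a_0}$ and that $[-a_0,0]\times\{0\}$ is a piece of $\gamma$ lying after $x$. Choose $a_1<a_0/4$ such that the disc $\{-a_0\}\times B_{a_1}$ lies in $I^+(x)\subset M$. Let $R_<$ be the set of points of $R$ whose vertical segment down to this disc lies in $M$. It is open and connected, $\partial_0$ is future directed on it, and $R_<\subset I^+(x)$. Hence $T\ge T(x)$ on $R_<$.

To prove (iii), let $\sigma\colon[0,1]\to R$ be causal, with $x^0$ decreasing and $\sigma([0,1))\subset R_<$. By (P), the point $z=\sigma(1)$ lies in $M$. The vertical segment below $z$ lies in the closure of $R_<$. Follow it downwards from $z$ for as long as it stays in $M$. By continuity, this piece is past directed and satisfies $T\ge T(x)$, so by (P) it stays in a compact subset of $M$. It is therefore the whole segment, and $z\in R_<$. Since $R_<$ is open, (iii) follows.

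Finally, write $R_<=\{x^0<h(\ul x)\}$ with $h\colon B_{a_1}\to(-a_0,a_0]$. Then $h(0)=0$. Applying (iii) to straight segments gives $h(y')\ge h(y)-2|y-y'|$. So $h$ is $2$-Lipschitz and $|h|<a_0/2$. Its graph misses $M$ because $M$ is open.
\end{proof}

\begin{lem}[Causal homotopies stay in the chart]\label{lem-hom}
Let $x,z\in R_<$ with $D(x,z)\subset R$. Let $(c_a)$ be a continuous family, indexed by an interval, of future directed causal curves in $M$ from $x$ to $z$. If one $c_a$ lies in $R_<$, then all of them lie in $R_<\cap D(x,z)$.
\end{lem}
\begin{proof}
The set of $a$ with $c_a\subset R_<$ is open, and for such $a$ we have $c_a\subset D(x,z)$. A curve $c_a$ with $a$ in the closure of this set therefore lies in $D(x,z)\subset R$. The time orientation of $M$ agrees with $\partial_0$ at $z$, hence along all of $c_a$. By (iii), $c_a\subset R_<$. So the set is also closed.
\end{proof}

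\section{Nets of diamonds at the boundary}\label{sec-net}
In Minkowski spacetime, the maximizer between the vertices of a diamond is its axis. For a continuous metric we have no control on the velocity of a maximizer. Time-separations still show that the small diamonds along the axis form a net for it, and that it visits them at the expected proper times.

\begin{lem}[A net for the maximizer]\label{lem-net}
Let $0<\lambda\le\frac14$, and consider an $\eps$-boundary chart with $\eps=\lambda^2/100$. Let $x,z$ lie on the same line, with $x^0<z^0$ and $D(x,z)\subset R$. Put $x_\vartheta:=x+\vartheta(z-x)$. Then:
\begin{enumerate}[(i)]
\item there is a causal curve $\sigma\subset R_<$ of maximal length $L>0$ among the causal curves in $R$ from $x$ to $z$;
\item if $\vartheta\in[\lambda,1-\lambda]$ and the part of $\sigma$ from $x$ to $w$ has length $\vartheta L$, then $w\in J(x_{\vartheta-\lambda},x_{\vartheta+\lambda})$.
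\end{enumerate}
\end{lem}
\begin{proof}
Parametrized by $x^0$, the competitors are uniformly Lipschitz and stay in $D(x,z)$. For continuous metrics, uniform limits of such curves are causal and the length is upper semi-continuous \cite[Thm.\ 1.5 and \S6]{Sae}. So a maximizer exists, and it lies in $J(x,z)\subset R_<$.

After translating and rescaling, $x=0$ and $z=(1,0)$. The axis is a competitor, so $L\ge\sqrt{1-\eps}$. Compare $\tilde g$ with the constant metric $-(1+\eps)(\dd x^0)^2+(1-\eps)|\dd\ul x|^2$, for which straight segments maximize. This gives
\begin{align*}
(1-\eps)\vartheta^2&\le(1+\eps)(w^0)^2-(1-\eps)|\ul w|^2,\\
(1-\eps)(1-\vartheta)^2&\le(1+\eps)(1-w^0)^2-(1-\eps)|\ul w|^2.
\end{align*}
Hence $w^0\ge(1-\eps)\vartheta$ and $1-w^0\ge(1-\eps)(1-\vartheta)$, so that $|w^0-\vartheta|\le\eps$. The first inequality now yields $(1-\eps)|\ul w|^2\le5\eps$. Thus $|\ul w|\le3\sqrt\eps\le(\lambda-\eps)/2$, and the straight segments from $x_{\vartheta-\lambda}$ to $w$ and from $w$ to $x_{\vartheta+\lambda}$ are timelike.
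\end{proof}

We can now state the criterion. When we say that $g$ is $C^1$ on an open set, we allow a $C^1$ change of coordinates there.

\begin{thm}[Inextendibility criterion]\label{thm-crit}
Let $U\subset M$ be an open set on which $g$ is $C^1$, and let $t,F\colon U\to(0,\infty)$ be $C^1$ functions. Suppose that the following hold, with constants $N\ge1$ and $C,\eta>0$.
\begin{enumerate}[(a)]
\item Every future directed causal vector $X$ over $U$ satisfies
\[
X(t)<0,\qquad \frac1N\le\frac{X(\log F)}{X(\log t)}\le N.
\]
Moreover, $t\to0$ along every causal curve in $U$ which is future inextendible in $M$.
\item Along every future directed timelike geodesic in $U$, the quantity $F|\dot t|/t$ is non-increasing.
\item $\displaystyle\int_{\{t<\delta\}}F^{-1}\,\dd\vol_g\le C\delta^\eta$ for all $0<\delta\le1$.
\end{enumerate}
Then no boundary chart of any $C^0$-extension of $M$ satisfies $R_<\subset U$.
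\end{thm}
\begin{proof}
Suppose that there is such a chart. Fix $\kappa$ with $\frac{N}{N+\eta}<\kappa<1$, and then $\lambda\in(0,\frac14]$ with $4N^2\lambda\le\lambda^\kappa$. Shrink the chart so that $\eps=\lambda^2/100$. By (a), both $t$ and $F$ decrease along future directed causal curves in $R_<$, and both tend to zero along every line.
\smallskip

\textbf{Step 1}. Decay along a geodesic.\\
Let $\sigma\colon[0,L]\to U$ be a future directed timelike geodesic. By (a), the ratio of $|\dot F|$ to $F|\dot t|/t$ lies in $[1/N,N]$. So (b) gives $|\dot F(s')|\le N^2|\dot F(s)|$ for $s\le s'$. Put $s_1=(1-2\lambda)L$. The minimum of $|\dot F|$ on $[0,s_1]$ is at most $F(\sigma(0))/s_1$. Integrating over $[s_1,L]$, we get
\begin{equation}\label{eq-conv}
F(\sigma(s_1))\le F(\sigma(L))+\frac{2\lambda N^2}{1-2\lambda}F(\sigma(0))
\le F(\sigma(L))+\lambda^\kappa F(\sigma(0)).
\end{equation}

\textbf{Step 2}. Decay along the lines of the chart.\\
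Let $|y|\le a_1/2$ and $0<d'<d\le d_0:=a_1/8$. Put $x=x_y(d)$ and $z=x_y(d')$. Then $D(x,z)\subset R$. The curve $\sigma$ of Lemma \ref{lem-net} is maximizing in the spacetime $R_<\subset U$ and has positive length. For $C^1$ metrics, such a curve is a timelike geodesic after reparametrization \cite{LLS}.

Lemma \ref{lem-net} with $\vartheta=1-2\lambda$ shows that $\sigma(s_1)$ lies in the causal past of $x_{1-\lambda}$ within $R_<$. So \eqref{eq-conv} gives
\[
F(x_{1-\lambda})\le F(z)+\lambda^\kappa F(x).
\]
As $d'\to0$, we have $F(z)\to0$ and $x_{1-\lambda}\to x_y(\lambda d)$. Therefore
\[
F(x_y(\lambda d))\le\lambda^\kappa F(x_y(d)).
\]
We iterate this, choosing a new geodesic at each scale. For $d=\lambda^jd_0$ we obtain $F(x_y(d))\le\lambda^{j\kappa}F(x_y(d_0))$. By (a), it follows that $t(x_y(d))\le\lambda^{j\kappa/N}t(x_y(d_0))$. The points $x_y(d_0)$ form a compact subset of $U$. So there is a constant $C_1$ such that
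\begin{equation}\label{eq-hold}
F(x_y(d))\le C_1d^\kappa,\qquad t(x_y(d))\le C_1d^{\kappa/N}
\end{equation}
for all $|y|\le a_1/2$ and all $d=\lambda^jd_0$, $j\in\mathbb N$.
\smallskip

\textbf{Step 3}. Counting diamonds.\\
For such $d$, let $y$ run through the points of the lattice $2d\,\mathbb Z^{n-1}$ in $B_{a_1/2}$. Consider the diamonds
\[
J_y:=J\big(x_y(d),x_y(d/2)\big)\subset R_<.
\]
Each projects into the closed ball of radius $d/2$ about $y$, so they are disjoint. With a constant $c>0$ independent of $d$, there are at least $c\,d^{1-n}$ of them, and each has volume at least $c\,d^n$. On $J_y$, the functions $F$ and $t$ are bounded by their values at the past vertex. By \eqref{eq-hold} and (c), for small $d$,
\[
\frac{c^2}{C_1}\,d^{1-\kappa}\le\sum_y\int_{J_y}F^{-1}\,\dd\vol_g\le C\big(2C_1d^{\kappa/N}\big)^\eta.
\]
Our choice of $\kappa$ means that $1-\kappa<\kappa\eta/N$. So this fails as $j\to\infty$.
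\end{proof}

\begin{rem}[A borderline example]
The flat Kasner metric $-\dd t^2+t^2\dd x_1^2+\dd x_2^2+\dd x_3^2$ on $(0,1)\times T^3$, with future towards $t=0$, extends smoothly. It satisfies {\rm(a)} and {\rm(b)} with $F=t^2$, and the integral in {\rm(c)} diverges only logarithmically.
\end{rem}

\section{Spherical collapse of a scalar field}\label{sec-sph}

\subsection{Censored solutions}
Let $SO(3)$ act isometrically on a four-dimensional spacetime $(M,g)$, fixing a timelike curve $\Gamma$, the \emph{centre}. The quotient $\Q$ carries null coordinates $(u,v)$ which increase to the future, and $\Gamma=\{u=v\}$. The natural map $\Q\times S^2\to M$ is continuous and onto, and it identifies $M\setminus\Gamma$ with $(\Q\setminus\Gamma)\times S^2$. There
\[
g=-\Omega^2\,\dd u\,\dd v+r^2\dd\omega^2,\qquad 1-\frac{2m}r:=-\frac{4r_ur_v}{\Omega^2},
\]
where $m$ is the Hawking mass. The Einstein--scalar field equations $\mathrm{Ric}=2\,\dd\phi\otimes\dd\phi$, $\Box\phi=0$ take the form
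\begin{gather}
\partial_v(rr_u)=\partial_u(rr_v)=-\tfrac14\Omega^2,\label{eq-r}\\
\partial_u(\Omega^{-2}r_u)=-r\Omega^{-2}\phi_u^2,\qquad
\partial_v(\Omega^{-2}r_v)=-r\Omega^{-2}\phi_v^2,\label{eq-ray}\\
\partial_v(r\phi_u)=-r_u\phi_v,\qquad\partial_u(r\phi_v)=-r_v\phi_u.\label{eq-wave}
\end{gather}
We ask only that $g$ be continuous on $M$, and that away from $\Gamma$ we have $r,\phi\in C^1$ and $\Omega\in C^0$, with \eqref{eq-r}--\eqref{eq-wave} holding classically. This includes smooth solutions and the absolutely continuous solutions of \cite{Chr93,Chr99}.

\begin{defi}[Censored solution]\label{def-cens}
A solution is \emph{censored} if $r_u<0$ and $m\ge0$ away from $\Gamma$, and if the null coordinates can be chosen so that
\[
\Q=\{(u,v):\ T_0>0,\ u\le v<1,\ u<f(v)\}.
\]
Here $T_0=u$ for data on a light cone, and $T_0=u+v$ for data on a spacelike slice. The function $f\colon(0,1]\to\R$ is continuous, and we require:
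\begin{enumerate}[(i)]
\item either $f\equiv1$, or there is $b\in(0,1)$ such that $f=b$ on $(0,b]$ and $f$ is strictly decreasing on $[b,1]$;
\item in the second case, $r$ extends continuously by zero to $\Sing:=\{(f(v),v):b<v<1\}$;
\item $r(u,v)\to\infty$ as $v\to1$, on every outgoing ray with $u<f(1)$.
\end{enumerate}
\end{defi}

The first case of (i) is dispersion. The second is a black hole whose spacelike singularity $\Sing$ runs from the endpoint $(b,b)$ of the centre to timelike infinity. Property (P) holds with $T=\log T_0$.

The following result is needed only to know that the definition is generic. See also \cite{Kom} for the Penrose diagram.

\begin{thm}[Christodoulou \cite{Chr91,Chr93,Chr99}]
Consider absolutely continuous data on a complete outgoing light cone, in the sense of \cite{Chr99}. Outside an exceptional set of positive codimension, the maximal future development is censored.
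\end{thm}

\begin{thm}[$C^0$ censorship in spherical collapse]\label{thm-sph}
Every censored solution is future $C^0$-inextendible. In particular, this holds for Christodoulou's generic solutions.
\end{thm}

Let a timelike curve end at a future boundary point. Along it, $(u,v)$ converges to some $(u_*,v_*)$. This limit is not in $\Q$, since otherwise the curve would stay in a compact subset of $M$. So there are three possibilities:
\begin{equation}\label{eq-tri}
(u_*,v_*)\in\Sing,\qquad v_*=1,\qquad\text{or}\qquad(u_*,v_*)=(b,b).
\end{equation}
We treat them in turn.

\subsection{The spacelike singularity}
\begin{prop}[No extension through $\Sing$]\label{prop-S}
The first case in \eqref{eq-tri} does not occur.
\end{prop}
\begin{proof}
Suppose that $(u_*,v_*)\in\Sing$.
\smallskip

\textbf{Step 1}. A trapped rectangle.\\
Along the ray $u=u_*$ we have $r\to0$. So there are $v_0\in(b,v_*)$ and then $u_0<u_*$ with $r_v(u_0,v_0)<0$. As $f$ is continuous and strictly decreasing on $[b,1]$, we can choose $u_1>u_*$ and $v_1>v_*$ such that $(u_1,v_0)$ and $(u_0,v_1)$ lie in $\Q$. Put
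\[
\mathcal R:=\Q\cap\big([u_0,u_1]\times[v_0,v_1]\big),
\]
and let $U\subset M$ be the preimage of the interior of $\mathcal R$. The two past sides of $\mathcal R$ are compact segments in $\Q\setminus\Gamma$. By \eqref{eq-ray}, $r_v<0$ on the side $u=u_0$. By \eqref{eq-r}, $r_v<0$ on all of $\mathcal R$.

If $x$ is late enough on the given curve, then $I^+(x)\subset U$, again by the monotonicity of $f$. Lemma \ref{lem-chart} then gives a boundary chart with $R_<\subset U$. We will contradict Theorem \ref{thm-crit}.

On $\mathcal R$ define
\[
\chi:=\frac{\Omega^2}{4r_ur_v}=\frac{r}{2m-r}>0,\qquad
\alpha:=\frac{r\phi_u}{r_u},\qquad\beta:=\frac{r\phi_v}{r_v}.
\]
The equations \eqref{eq-r}--\eqref{eq-wave} give
\begin{align}
\partial_u\log\chi&=(1+\chi+\alpha^2)\frac{r_u}r,&
\partial_v\log\chi&=(1+\chi+\beta^2)\frac{r_v}r,\label{eq-chi}\\
\partial_v\log(r|r_u|)&=\chi\frac{|r_v|}r,&
\partial_u\log(r|r_v|)&=\chi\frac{|r_u|}r,\label{eq-rr}\\
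\partial_v\alpha&=\big(\beta-(1+\chi)\alpha\big)\frac{|r_v|}r,&
\partial_u\beta&=\big(\alpha-(1+\chi)\beta\big)\frac{|r_u|}r.\label{eq-ab}
\end{align}
Reparametrize $u$ and $v$ so that $r_u=-1$ on $v=v_0$ and $r_v=-1$ on $u=u_0$. By \eqref{eq-chi}, $\chi$ is $C^1$. Integrating \eqref{eq-rr} from the past sides then shows that $r_u$ and $r_v$ are $C^1$. So $r\in C^2$ and $\Omega^2=4\chi r_ur_v\in C^1$.
\smallskip

\textbf{Step 2}. The functions $\chi/r$, $r|r_v|$, $\alpha$ and $\beta$ are bounded on $\mathcal R$.\\
By \eqref{eq-chi}, $\chi/r$ decreases in both $u$ and $v$, so it is bounded. Then \eqref{eq-rr} bounds $r|r_v|$.

The bound on $\alpha$ and $\beta$ is a form of the estimate of An and Zhang \cite{AZ}, and it follows from a maximum principle. Let $\Psi$ be strictly larger than $|\alpha|$ and $|\beta|$ on both past sides. Suppose that $\max(|\alpha|,|\beta|)\ge\Psi$ at some point of $\mathcal R$. The past of that point in $\mathcal R$ is compact. In it, take a point with $\max(|\alpha|,|\beta|)\ge\Psi$ and with $u+v$ minimal. This point is not on the past sides, and the maximum there equals $\Psi$. If $|\alpha|=\Psi$ there, then $\partial_v\alpha^2<0$ by \eqref{eq-ab}. If $|\beta|=\Psi$, then $\partial_u\beta^2<0$. Either case contradicts minimality.
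\smallskip

\textbf{Step 3}. Conditions (a) and (c).\\
We take
\[
t:=r,\qquad F:=r^{3/2}\chi.
\]
Along a future directed causal curve put $A:=-r_u\dot u\ge0$ and $B:=-r_v\dot v\ge0$. Then $-\dot r=A+B>0$, and \eqref{eq-chi} gives
\begin{equation}\label{eq-F}
-r\,\frac{\dd}{\dd s}\log F=\Big(\frac52+\chi\Big)(A+B)+\alpha^2A+\beta^2B.
\end{equation}
By Step 2, $\dd\log F/\dd\log r$ lies between $\frac52$ and a constant. Inextendible causal curves in $U$ end on $\Sing$, where $r=0$. This proves (a). Next,
\[
F^{-1}\dd\vol_g=\frac{\Omega^2r^2}{2F}\,\dd u\,\dd v\,\dd\omega
=2\,(r|r_v|)\,r^{-1/2}|r_u|\,\dd u\,\dd v\,\dd\omega .
\]
We integrate first in $u$ and use the bound on $r|r_v|$. This gives (c) with $\eta=\frac12$.
\smallskip

\textbf{Step 4}. The monotonicity formula (b).\\
A timelike geodesic satisfies $r^2|\dot\omega|^2\le\Omega^2\dot u\dot v$ and
\[
\ddot u+(\partial_u\log\Omega^2)\,\dot u^2+2r\Omega^{-2}r_v|\dot\omega|^2=0,
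\]
as well as the same equation with $u$ and $v$ exchanged. By \eqref{eq-r}, $rr_{uv}=-(1+\chi)r_ur_v$. Using this and \eqref{eq-ray}, we find
\begin{align*}
-r\ddot r&=\alpha^2A^2+\beta^2B^2+2(1+\chi)AB+4r_ur_v\Omega^{-2}r^2|\dot\omega|^2\\
&\le\alpha^2A^2+\beta^2B^2+(6+2\chi)AB.
\end{align*}
Let $G:=F|\dot r|/r=F(A+B)/r$. With \eqref{eq-F}, we obtain
\begin{align*}
r(A+B)\frac{\dd}{\dd s}\log G
&=-r\ddot r-\Big(\frac32+\chi\Big)(A+B)^2-(\alpha^2A+\beta^2B)(A+B)\\
&\le-\frac32(A-B)^2-\chi(A^2+B^2)-(\alpha^2+\beta^2)AB\ \le\ 0.
\end{align*}
So (b) holds, and Theorem \ref{thm-crit} gives the contradiction.
\end{proof}

\begin{rem}[Other matter]
The wave equation was used only to bound $\alpha$ and $\beta$. The same proof applies to a $C^2$ spherically symmetric metric on a trapped rectangle as in Step 1, provided that \eqref{eq-r} holds and that
\[
\alpha^2:=\frac{r^2\mathrm{Ric}_{uu}}{2r_u^2},\qquad\beta^2:=\frac{r^2\mathrm{Ric}_{vv}}{2r_v^2}
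\]
are non-negative and bounded. An example is the ingoing Vaidya metric with smooth non-decreasing mass, near points of the singularity where $m>0$. There $\alpha=0$ and $\beta^2=4m'\chi^2$. Compare \cite{MSS}.
\end{rem}

\subsection{The centre and infinity}
Near the point $(b,b)$ we have no estimates on the solution, so we argue causally. The next lemma shows that a boundary chart contains whole radial diamonds, even though its lines need not be radial.

\begin{lem}[Radial diamonds lie in the chart]\label{lem-rad}
Consider a line of a boundary chart which misses $\Gamma$. Let $p$ be its endpoint and $W\subset R$ a neighbourhood of $p$. Then there is a point $(u_1,v_1,\omega_1)$ on the line such that every later point $(u_2,v_2,\omega_2)$ of the line satisfies
\[
\{(u,v,\omega_2):\ u_1\le u\le u_2,\ v_1\le v\le v_2,\ u\le v\}\subset W.
\]
\end{lem}
\begin{proof}
The projection of the line to $S^2$ is a $C^1$ curve, so it has measure zero. We can therefore start at a suitable point $x\in R_<$ near $p$, join the line by a short timelike segment, and then follow the line. This gives a piecewise $C^1$ timelike curve
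\[
c=(\bar c,\omega)\colon[0,1)\to R_<\setminus\Gamma,\qquad\bar c=(u,v),
\]
such that $D(x,p)\subset W$ and $\omega(s)$ is never antipodal to $\omega(0)$.

A curve with projection $\bar c$ is causal exactly when its angular speed is at most $w:=\Omega\sqrt{u'v'}/r$. We have $|\omega'|<w$, and so
\[
\sup_s\,\mathrm{dist}_{S^2}(\omega(0),\omega(s))\le\min\Big(\pi,\int_0^1|\omega'|\Big)<\int_0^1w\ \in(0,\infty].
\]
Choose $s_1<1$, with $c(s_1)$ on the line, such that $\int_0^{s_1}w$ exceeds this supremum. Fix $s_2\in(s_1,1)$. We deform $c|_{[0,s_2]}$ in three stages, keeping its endpoints fixed.
\begin{enumerate}[(1)]
\item Let $a$ increase from $0$ to $s_2$. On $[0,a]$, replace $\omega$ by the shortest arc from $\omega(0)$ to $\omega(a)$, traversed with speed proportional to $w$. This speed is at most $w$. The arc depends continuously on $a$, because the antipode is avoided.
\item Let $a$ decrease from $s_2$ to $s_1$. Traverse the shortest arc from $\omega(0)$ to $\omega(s_2)$ during $[0,a]$, with speed proportional to $w$, and stay at $\omega(s_2)$ afterwards. The speed is at most $w$ by the choice of $s_1$.
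\item The curve is now radial on $[s_1,s_2]$. Let $e\colon[s_1,s_2]\to\{u\le v\}$ be a broken line from $\bar c(s_1)$ to $\bar c(s_2)$ with non-decreasing coordinates. On $[s_1,s_2]$, replace $\bar c$ by $(1-a)\bar c+a\,e$, for $0\le a<1$. These curves lie in $\Q\setminus\Gamma$ and have increasing coordinates.
\end{enumerate}
All the curves so obtained are causal. By Lemma \ref{lem-hom} they lie in $D(x,c(s_2))\subset D(x,p)$. Letting $a\to1$ in the last stage, we see that the curve $(e,\omega(s_2))$ lies in the compact set $D(x,p)\subset W$. Every point of the radial diamond with vertices $\bar c(s_1)$ and $\bar c(s_2)$ lies on some broken line $e$.
\end{proof}

\begin{prop}[Infinity and the centre]\label{prop-C}
Consider a line of a boundary chart which misses $\Gamma$, with endpoint $p$ and limit $(u_*,v_*)$. Then:
\begin{enumerate}[(i)]
\item $v_*<1$;
\item if $(u_*,v_*)=(b,b)$, then the centre converges to $p$ in $\tilde M$ as $u\to b$.
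\end{enumerate}
\end{prop}
\begin{proof}
(i) Suppose that $v_*=1$, so that $u_*\le f(1)$. Apply Lemma \ref{lem-rad} with $W=R$. Fix $\bar u$ with $u_1<\bar u<\min(u_*,v_1)$. For every $\bar v\in(v_1,1)$, the strip $[u_1,\bar u]\times[v_1,\bar v]$ lies in $R$ at some fixed angle.

Put $V(v):=r(\bar u,v)$. Then $V\to\infty$ as $v\to1$, and so $V'>0$ by \eqref{eq-ray}. Equation \eqref{eq-r} can be written as $r_{uv}=-m\Omega^2/(2r^2)\le0$. Hence on the strip $|r_u|\ge c_1>0$, where $c_1$ is the minimum of $|r_u|$ on $[u_1,\bar u]\times\{v_1\}$. By \eqref{eq-ray}, $\Omega^2/|r_u|$ is non-increasing in $u$. On $u=\bar u$ it is at least $4V'$, because $m\ge0$. Therefore
\[
\Omega^2\ge4c_1V'(v)\quad\text{on the strip}.
\]
The diagonal of the strip in the coordinates $(u,V)$ is thus a timelike curve in $R$ of length at least
\[
2\sqrt{c_1(\bar u-u_1)\big(V(\bar v)-V(v_1)\big)}.
\]
This tends to infinity as $\bar v\to1$. But causal curves in $R$ have length at most $4a_0$, a contradiction.

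(ii) Let $W$ be any neighbourhood of $p$ in $R$. In Lemma \ref{lem-rad} we have $v_1<b$, and the radial diamond contains the central points $(u,u)$ with $v_1\le u\le u_2$. Let $u_2\to b$. Then $W$ contains the whole part $v_1\le u<b$ of the centre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sph}]
Suppose that some $C^0$-extension has a future boundary point, and take a boundary chart there. The projection of $\Gamma\cap R_<$ to $B_{a_1}\subset\R^3$ has measure zero. So there are two distinct lines which miss $\Gamma$. By \eqref{eq-tri}, Proposition \ref{prop-S} and Proposition \ref{prop-C}(i), the solution is a black hole and both lines have limit $(b,b)$. By Proposition \ref{prop-C}(ii), the centre converges to the endpoints of both lines. These endpoints are distinct, which is impossible.
\end{proof}

\section{Gowdy spacetimes}\label{sec-gow}
A \emph{$T^3$-Gowdy vacuum spacetime} is a smooth Ricci-flat metric on $(0,\infty)\times T^3$ of the form
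\[
g=E\,(-\dd t^2+\dd\theta^2)+t\big(e^P(\dd\xi+Q\,\dd\zeta)^2+e^{-P}\dd\zeta^2\big),\qquad E=t^{-1/2}e^{\Lambda/2},
\]
where $P,Q,\Lambda$ depend only on $(t,\theta)$. Put
\[
\K:=t^2(P_t^2+e^{2P}Q_t^2),\qquad\mathcal P:=t^2(P_\theta^2+e^{2P}Q_\theta^2).
\]
The constraint equations read
\begin{equation}\label{eq-con}
t\Lambda_t=\K+\mathcal P,\qquad\Lambda_\theta=2t(P_tP_\theta+e^{2P}Q_tQ_\theta).
\end{equation}
In particular, $|\Lambda_\theta|\le\Lambda_t$. We use the following known facts.

\begin{thm}[Ringstr\"om \cite{Rin04,Rin06,Rin09}]\label{thm-rin}
In every $T^3$-Gowdy vacuum spacetime:
\begin{enumerate}[(i)]
\item $\K+\mathcal P$ is bounded on $\{t\le t_1\}$, for each $t_1>0$;
\item the limit $v_\infty(\theta):=\lim_{t\to0}\sqrt{\K(t,\theta)}$ exists for every $\theta\in S^1$;
\item causal geodesics are complete in the direction of increasing $t$.
\end{enumerate}
Moreover, there is a set of smooth Gowdy data, open and dense in the $C^\infty$ topology, for which $0<v_\infty<1$ outside finitely many points.
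\end{thm}

\begin{thm}[$C^0$ censorship in Gowdy spacetimes]\label{thm-gow}
If a $T^3$-Gowdy vacuum spacetime has a $C^0$-extension, then $\{v_\infty\ne1\}$ is meagre in some open interval of $S^1$. In particular, the development is $C^0$-inextendible for an open and dense set of smooth Gowdy data.
\end{thm}

From now on we orient time so that $t$ \emph{decreases} to the future. Then (P) holds with $T=-t$.

\begin{lem}[Monotonicity in Gowdy spacetimes]\label{lem-gow}
Let $0\le\eta\le\frac14$, and let $U\subset\{t<t_1\}$ be an open set on which $(1-\sqrt\K)^2\ge4\eta$. Then $t$ and $F:=t^{2-\eta}E$ satisfy conditions {\rm(a)} and {\rm(b)} of Theorem \ref{thm-crit} on $U$. Moreover,
\begin{equation}\label{eq-gvol}
F^{-1}\dd\vol_g=t^{\eta-1}\,\dd t\,\dd\theta\,\dd\xi\,\dd\zeta.
\end{equation}
\end{lem}
\begin{proof}
The volume density is $tE$, which gives \eqref{eq-gvol}. Along a causal curve we have $|\dd\theta/\dd t|\le1$ and
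\[
\frac{\dd\log F}{\dd\log t}=\frac32-\eta+\frac t2\Big(\Lambda_t+\Lambda_\theta\frac{\dd\theta}{\dd t}\Big).
\]
By \eqref{eq-con} and Theorem \ref{thm-rin}(i), this lies between $1$ and a constant. The slices are compact, so $t\to0$ along future inextendible causal curves. This proves (a).

For (b), take a unit speed timelike geodesic with conserved momenta $k_1,k_2$ along $\partial_\xi,\partial_\zeta$. Define the following functions of $(t,\theta)$:
\[
a:=e^{-P/2}k_1,\qquad b:=e^{P/2}(k_2-Qk_1),\qquad Z:=1+\frac{a^2+b^2}t.
\]
Put $\Pi:=E\dot t$. The normalization of the geodesic is $E(\dot t^2-\dot\theta^2)=Z$, and its equation for $t$ is $\dot\Pi=\partial_t(EZ)/(2E)$. Hence, along the geodesic,
\begin{equation}\label{eq-Pi}
\frac{\dd\Pi^2}{\dd t}=\partial_t(EZ),\qquad\Pi^2\ge EZ.
\end{equation}
Now
\[
\partial_t(a^2+b^2)=P_t(b^2-a^2)-2ab\,e^PQ_t\ \ge\ -\frac{\sqrt\K}t\,(a^2+b^2),
\]
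by the Cauchy--Schwarz inequality. So $t\,\partial_t\log Z\ge-1-\sqrt\K$. By \eqref{eq-con}, $t\,\partial_t\log E\ge\frac12(\K-1)$. Adding these, we get
\[
t\,\partial_t\log(EZ)\ge-2+\tfrac12\big(1-\sqrt\K\big)^2\ge-(2-2\eta).
\]
By \eqref{eq-Pi}, it follows that $t\,\dd\Pi^2/\dd t\ge-(2-2\eta)\Pi^2$. Thus $t^{1-\eta}|\Pi|=F|\dot t|/t$ is a non-decreasing function of $t$, which is (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gow}]
Every $C^0$-extension has a future or a past boundary point \cite[Lem.\ 2.17]{Sbi18a}. A smooth globally hyperbolic spacetime has no boundary points in a time direction in which it is timelike geodesically complete \cite{GLS}. By Theorem \ref{thm-rin}(iii), there is therefore a boundary point in the direction of decreasing $t$. Take a boundary chart there. By Lemma \ref{lem-chart}, we may assume that $R_<\subset\{t<t_1\}$ for some $t_1$.

Along the line over $y\in B_{a_1}$ we have $t\to0$. Since $|\dd\theta/\dd t|\le1$, the coordinate $\theta$ converges to some $\Theta(y)\in S^1$, and
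\begin{equation}\label{eq-theta}
\mathrm{dist}_{S^1}(\theta,\Theta(y))\le t\quad\text{on that line}.
\end{equation}
The functions $t$ and $\theta$ are continuous on $R_<$, so \eqref{eq-theta} shows that $\Theta$ is continuous. We distinguish two cases.
\smallskip

\noindent\underline{Case 1:} $\Theta$ is constant, equal to $\theta_0$.\\
By \eqref{eq-theta}, $R_<$ lies in $U:=\{t<t_1,\ \mathrm{dist}_{S^1}(\theta,\theta_0)<2t\}$. Lemma \ref{lem-gow} applies on $U$ with $\eta=0$. The range of $\theta$ on a slice of $U$ has length at most $4t$. So \eqref{eq-gvol} gives $\int_{U\cap\{t<\delta\}}F^{-1}\dd\vol_g\le C\delta$. This contradicts Theorem \ref{thm-crit}.
\smallskip

\noindent\underline{Case 2:} The image of $\Theta$ contains an open interval $I$.\\
The set $\{v_\infty\ne1\}$ is the union of the closed sets
\[
S_j:=\big\{\theta:\ |1-\sqrt{\K(t,\theta)}|\ge1/j\ \text{ for all }t\le1/j\big\},\qquad j\ge1.
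\]
Suppose that it is not meagre in $I$. Then some $S_j$ contains an open interval $I'\subset I$. On $U:=\{t<1/j,\ \theta\in I'\}$, Lemma \ref{lem-gow} applies with $\eta=1/(4j^2)$, and \eqref{eq-gvol} gives condition (c).

Choose a line with $\Theta(y)\in I'$. If $x$ is late enough on it, then $I^+(x)\subset U$. Lemma \ref{lem-chart} gives a new boundary chart, at the endpoint of this line, with $R_<\subset U$. This contradicts Theorem \ref{thm-crit}. Hence $\{v_\infty\ne1\}$ is meagre in $I$.
\smallskip

For the open and dense set of data in Theorem \ref{thm-rin}, the set $\{v_\infty\ne1\}$ has finite complement. By Baire's theorem it is not meagre in any interval, which proves the last assertion.
\end{proof}

\end{document}
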